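\documentclass[10pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand\Re{\mathrm{Re}\,}
\renewcommand\Im{\mathrm{Im}\,}

\begin{document}

\title{The endpoint multilinear restriction estimate for paraboloids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the multilinear restriction conjecture of Bennett, Carbery and Tao, endpoint included, for elliptic and hyperbolic paraboloids in every dimension: the product of $d+1$ transversal Schr\"odinger waves on $\R^{1+d}$ with $L^2$ data belongs to $L^{2/d}$. The proof is a virial computation whose convex weight solves a Monge--Amp\`ere equation driven by the mass density. In the appendix we deduce the corresponding estimates for fewer factors.
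\end{abstract}

\maketitle

\section{Introduction}

Over the last twenty years, multilinear restriction estimates have become a basic tool in Fourier analysis and dispersive equations. They originate in the work of Bennett, Carbery and Tao \cite{BCT}, and they underlie both the Bourgain--Guth method \cite{BG} and the decoupling theorem \cite{BD}. The conjecture made in \cite{BCT} reduces to a single endpoint inequality, which was obtained there up to an arbitrarily small power loss. Its geometric counterpart, the endpoint multilinear Kakeya inequality, was later proved by Guth \cite{Gu} (see also \cite{CV}). As far as we know, the endpoint restriction inequality has remained open in every ambient dimension larger than two, even for the paraboloid.

We consider the linear Schr\"odinger equation
\begin{equation}\label{schr}
i\partial_t u+\dv(A\nabla u)=0,\qquad (t,x)\in\R\times\R^d,
\end{equation}
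where $d\geq1$ and $A$ is a real, symmetric, invertible matrix of any signature. Its solutions are given by the extension operator
\[
Ef(t,x)=\int_{\R^d}e^{i(x\cdot\xi-t\,A\xi\cdot\xi)}f(\xi)\,d\xi
\]
of the paraboloid $\{\tau=-A\xi\cdot\xi\}$, whose normal at the point above $\xi$ is $(1,2A\xi)$. We set
\[
\Theta(\xi_0,\dots,\xi_d)=\det\begin{pmatrix}1&\cdots&1\\ A\xi_0&\cdots&A\xi_d\end{pmatrix}.
\]
Compact sets $U_0,\dots,U_d\subset\R^d$ are called transversal if $\Theta$ does not vanish on $U_0\times\dots\times U_d$. For the paraboloid, the conjecture states that in this situation $(f_0,\dots,f_d)\mapsto\prod_jEf_j$ is bounded from $\prod_jL^2(U_j)$ to $L^{2/d}(\R^{1+d})$. Our main result proves it.

\begin{thm}\label{main}
Let $U_0,\dots,U_d\subset\R^d$ be transversal compact sets, let $U$ be their union, and let $\theta>0$ and $\kappa\geq1$ be such that
\begin{equation}\label{transv}
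|\Theta|\geq\theta\ \text{ on } U_0\times\dots\times U_d,\qquad |\Theta|\leq\kappa\theta\ \text{ on } U^{d+1}.
\end{equation}
There exists $C$, depending only on $d$ and $\kappa$, such that for all $f_j\in L^2$ supported in $U_j$,
\begin{equation}\label{endpoint}
\Big\|\prod_{j=0}^dEf_j\Big\|_{L^{2/d}(\R^{1+d})}\leq C\,\theta^{-\frac12}\prod_{j=0}^d\|f_j\|_{L^2}.
\end{equation}
\end{thm}

By compactness, every transversal family satisfies \eqref{transv} for some $\theta$ and $\kappa$. We deduce Theorem \ref{main} from an estimate which needs neither transversality nor frequency localization. It concerns the Wronskian
\[
W(u_0,\dots,u_d)=\det\begin{pmatrix}u_0&\cdots&u_d\\ A\nabla u_0&\cdots&A\nabla u_d\end{pmatrix}.
\]

\begin{thm}\label{wronsk}
Let $u_0,\dots,u_d\in\mathcal C(\R;H^1(\R^d))$ solve \eqref{schr}. Then
\[
\int_\R\int_{\R^d}|W(u_0,\dots,u_d)|^{\frac2d}\,dx\,dt\leq\frac1{\sqrt d}
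\Big(\sum_{j=0}^d\|u_j(0)\|_{L^2}^2\Big)^{\frac12+\frac1d}\Big(\sum_{j=0}^d\|A\nabla u_j(0)\|_{L^2}^2\Big)^{\frac12}.
\]
\end{thm}

Let us compare \eqref{endpoint} with earlier results. For $d=1$ it is classical. For $d\geq2$, the estimate of \cite{BCT} holds on a ball of radius $R$ with a constant $C_\varepsilon R^\varepsilon$ (see \cite{Bej} for another proof). Guth's theorem allows one to lower this loss to a power of $\log R$, see \cite{Be,Zh}. Tao \cite{Ta} removed the loss in $L^p$ for every $p>2/d$, with a constant that blows up as $p\to2/d$. All these results hold for general transversal hypersurfaces. For the elliptic paraboloid with $d=2$, Ramos \cite{Ra} obtained the sharp factor $\theta^{-1/2}$, with a loss $R^\varepsilon$ but without our second condition in \eqref{transv}. The endpoint would follow from the Mizohata--Takeuchi conjecture \cite{CHV}, but that conjecture was disproved by Cairo \cite{Ca}.

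Our starting point is the appendix of the paper \cite{PTV} by Planchon, Tzvetkov and Visciglia. There a sharp bilinear estimate is proved by differentiating
\[
\iint\rho(x-y)\,|u(t,x)|^2|v(t,y)|^2\,dx\,dy
\]
twice in time, where $\rho$ is a convex function of one coordinate whose second derivative approximates a Dirac mass. The method comes from the bilinear virial identities of Planchon and Vega \cite{PV} (see also \cite{Pl}) and from the interaction Morawetz estimate of \cite{CKSTT}. It amounts to a virial identity with a convex weight $\phi$ that is built from the solutions, so that $\phi''$ is a mass density. We keep this scheme and replace the condition on $\phi''$ by
\[
\det\nabla^2\phi=\mathrm{const}\cdot\sum_j|u_j|^2 .
\]

Testing a conservation law against the solution of a Monge--Amp\`ere equation is the idea behind Serre's compensated integrability \cite{Se1,Se2}. Serre's theory requires a positive semidefinite stress tensor. It applies to gases, and also to families of tubes, for which it gives an inequality of multilinear Kakeya type. The stress tensor of \eqref{schr} is not positive, because it contains the quantum pressure. The point of this paper is that the quantum pressure has the right sign after integration against the weight above, provided that the weight is generated by the total mass density. The computation that shows this (Proposition \ref{signs}) is of a kind familiar in the regularity theory of optimal transport; for $A=I$ it is close to Kolesnikov's bounds by the Fisher information \cite{Ko}.

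We stress that we do not prove the conjecture of \cite{BCT} for general hypersurfaces. The argument uses that all the factors solve \eqref{schr} with the same matrix $A$, so that the quantum pressure depends only on the total density. It would be interesting to extend it to the sphere.

\section{Periodic framework and conservation laws}

We work first on the torus $\T=\R^d/L\Z^d$, and we will let $L\to\infty$ at the end. Up to and including Proposition \ref{virial}, $\int$ stands for integration over $\T$. We write
\[
D_k=\sum_{l=1}^dA_{kl}\partial_l,\qquad k=1,\dots,d,
\]
and $(a,b)=\sum_\alpha a_\alpha\bar b_\alpha$ for $a,b\in\C^N$. The divergence of a matrix field is taken row by row.

\begin{prop}\label{laws}
Let $N\geq d+1$ and let $u=(u_0,\dots,u_{N-1}):\R\times\T\to\C^N$. Assume that $u$ vanishes nowhere, and that each component solves \eqref{schr} and is a trigonometric polynomial in $x$. Define
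\[
n=|u|^2,\qquad J_k=2\,\Im(D_ku,u),\qquad S_{kl}=4\,\Re(D_ku,D_lu)-D_kD_ln .
\]
Then
\begin{equation}\label{cons}
\partial_tn+\dv J=0,\qquad \partial_tJ+\dv S=0 .
\end{equation}
Moreover
\begin{equation}\label{split}
S_{kl}=P_{kl}+\frac{J_kJ_l}{n}-n\,D_kD_l\log n,
\end{equation}
where $P$ is a real, symmetric, positive semidefinite matrix field satisfying
\begin{equation}\label{gram}
n\det P\geq4^d\,|W(u_0,\dots,u_d)|^2 .
\end{equation}
\end{prop}

\begin{proof}
{\em Proof of \eqref{cons}.} The quantities $n,J,S$ are sums over the components of $u$, so it is enough to consider a scalar solution $\sum_\xi c_\xi e^{i(x\cdot\xi-tA\xi\cdot\xi)}$. For a pair of frequencies $\xi,\eta$ we put
\[
w=A(\xi+\eta),\qquad e_{\xi\eta}=c_\xi\bar c_\eta\,e^{i(\xi-\eta)\cdot(x-tw)} .
\]
Since $A\xi\cdot\xi-A\eta\cdot\eta=(\xi-\eta)\cdot w$ and
\[
2\big(A\xi\otimes A\eta+A\eta\otimes A\xi\big)+A(\xi-\eta)\otimes A(\xi-\eta)=w\otimes w,
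\]
we have
\[
n=\sum_{\xi,\eta}e_{\xi\eta},\qquad J=\sum_{\xi,\eta}w\,e_{\xi\eta},\qquad S=\sum_{\xi,\eta}w\otimes w\,e_{\xi\eta}.
\]
Both identities in \eqref{cons} now follow from $(\partial_t+w\cdot\nabla)e_{\xi\eta}=0$.

\medskip
\noindent{\em Proof of \eqref{split} and \eqref{gram}.} Set $b_k=(D_ku,u)=\frac12(D_kn+iJ_k)$ and
\[
H_{kl}=(D_ku,D_lu)-\frac{b_k\bar b_l}{n},\qquad P=4\,\Re H=2(H+\bar H).
\]
The matrix $H$ is the Gram matrix of the projections of $D_1u,\dots,D_du$ on the orthogonal complement of $u$ in $\C^N$. Hence $H$, $\bar H$ and $P$ are positive semidefinite. From $4\,\Re(b_k\bar b_l)=D_kn\,D_ln+J_kJ_l$ we get
\[
S_{kl}=P_{kl}+\frac{J_kJ_l}n+\frac{D_kn\,D_ln}{n}-D_kD_ln,
\]
which is \eqref{split}.

The Gram determinant of the $d+1$ vectors $u,D_1u,\dots,D_du$ equals $n\det H$. By the Cauchy--Binet formula it is also the sum of the squared moduli of the maximal minors of the matrix formed by these vectors, and one of those minors is $W(u_0,\dots,u_d)$. Thus $n\det H\geq|W(u_0,\dots,u_d)|^2$. Finally, Minkowski's determinant inequality gives
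\[
(\det P)^{\frac1d}\geq2(\det H)^{\frac1d}+2(\det\bar H)^{\frac1d}=4(\det H)^{\frac1d},
\]
and \eqref{gram} follows.
\end{proof}

\section{The Monge--Amp\`ere weight and consequences}

The only deep result that we use is the solvability of the periodic Monge--Amp\`ere equation (see \cite{Li}, and also \cite{CL,CE}). It reads as follows: {\em if $F\in\mathcal C^\infty(\T)$ is positive and has mean value $1$, then there is a unique real $\psi\in\mathcal C^\infty(\T)$ with mean value $0$ such that $I+\nabla^2\psi$ is positive definite and $\det(I+\nabla^2\psi)=F$.} Our convex weight will be $\phi=\frac12|x|^2+\psi$.

\begin{prop}\label{weight}
Let $n\in\mathcal C^\infty(\R\times\T)$ be positive, with $M=\int n$ independent of $t$. There exists a real $\psi\in\mathcal C^\infty(\R\times\T)$ such that $\Phi=I+\nabla^2_x\psi$ is positive definite and
\begin{equation}\label{MA}
\det\Phi=\frac{L^d}{M}\,n .
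\end{equation}
It satisfies
\begin{equation}\label{piola}
|\nabla\psi|\leq\sqrt d\,L,\qquad \dv(n\Phi^{-1})=0,\qquad \dv\big(n\Phi^{-1}\nabla\partial_t\psi\big)=\partial_tn .
\end{equation}
\end{prop}

\begin{proof}
For each $t$, let $\psi(t)$ be the solution of \eqref{MA} with mean value $0$. Recall that the cofactor matrix of a Jacobian matrix is divergence free. We apply this to the map $x\mapsto x+\nabla\psi$. The derivative of $\mathcal F(\psi)=\det(I+\nabla^2\psi)-1$ is then
\begin{equation}\label{lin}
\mathcal F'(\psi)h=\dv\big(\mathrm{cof}(I+\nabla^2\psi)\nabla h\big).
\end{equation}
In particular $\mathcal F(\psi)$ always has mean value $0$. For every $m\geq0$, the map $\mathcal F$ is therefore a smooth map between the subspaces of $\mathcal C^{m+2,1/2}(\T)$ and $\mathcal C^{m,1/2}(\T)$ consisting of functions with mean value $0$. At $\psi(t)$ the operator \eqref{lin} is uniformly elliptic with smooth coefficients, so it is an isomorphism between these subspaces. The inverse function theorem gives a smooth branch of solutions of \eqref{MA} near each time. These solutions are smooth in $x$ by elliptic regularity, so by uniqueness they coincide with $\psi$. Hence $\psi$ is smooth in $(t,x)$.

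By \eqref{MA} we have $\mathrm{cof}\,\Phi=L^dM^{-1}n\Phi^{-1}$, which gives the second statement in \eqref{piola}. The third one follows by differentiating \eqref{MA} in time and using \eqref{lin}. For the first one, restrict $\partial_k\psi$ to a line parallel to the $k$-th axis. This function is $L$-periodic, it vanishes somewhere, and its derivative is at least $-1$. Thus $|\partial_k\psi|\leq L$.
\end{proof}

The next proposition is the core of the paper. It shows that the last two terms in \eqref{split} can be discarded in the virial identity: the first of them compensates the time dependence of the weight, and the second one has a sign.

\begin{prop}\label{signs}
Let $n,\psi,\Phi$ be as in Proposition \ref{weight}, and let $J$ be a smooth real vector field such that $\partial_tn+\dv J=0$. Then at every time
\begin{align}
\int\frac{\Phi J\cdot J}{n}+\int\nabla\partial_t\psi\cdot J&\geq0,\label{kinetic}\\
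-\sum_{k,l}\int n\,\Phi_{kl}\,D_kD_l\log n&\geq0.\label{quantum}
\end{align}
\end{prop}

\begin{proof}
{\em Proof of \eqref{kinetic}.} Put $Y=\nabla\partial_t\psi$. By \eqref{piola} the field $Z=J+n\Phi^{-1}Y$ is divergence free. Since $Y$ is the gradient of a periodic function, $\int Z\cdot Y=0$. Therefore
\[
0\leq\int\frac{\Phi Z\cdot Z}{n}=\int\frac{\Phi J\cdot J}{n}+\int Y\cdot J+\int Y\cdot Z=\int\frac{\Phi J\cdot J}{n}+\int Y\cdot J .
\]

\medskip
\noindent{\em Proof of \eqref{quantum}.} We sum over repeated indices. Let $\Phi^{ij}$ be the entries of $\Phi^{-1}$, and let $\Psi_i=\partial_i\Phi$, which is the symmetric matrix with entries $\partial_i\partial_k\partial_l\psi$. By \eqref{MA}, the functions $\log n$ and $\log\det\Phi$ differ by a constant. Differentiating twice, we obtain
\[
D_kD_l\log n=\Phi^{ij}\,\partial_i\partial_jD_kD_l\psi-\Phi^{ij}\Phi^{mp}\,(D_k\Phi)_{jm}(D_l\Phi)_{pi}.
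\]
Hence the left-hand side of \eqref{quantum} is $I+II$, where
\[
I=-\int n\,\Phi^{ij}\,\Phi_{kl}\,\partial_i\partial_jD_kD_l\psi,\qquad
II=\int n\,\Phi^{ij}\Phi^{mp}\,\Phi_{kl}\,(D_k\Phi)_{jm}(D_l\Phi)_{pi}.
\]
In $I$ we integrate by parts in $x_i$. We have $\partial_i(n\Phi^{ij})=0$ by \eqref{piola}, and $\partial_jD_kD_l\psi=(A\Psi_jA)_{kl}$, so
\[
I=\int n\,\Phi^{ij}\,\tr(\Psi_iA\Psi_jA).
\]
In $II$ we use the symmetry of the third derivatives of $\psi$, in the form $(D_k\Phi)_{jm}=(\Psi_jA)_{mk}$ and $(D_l\Phi)_{pi}=(\Psi_iA)_{pl}$. This gives
\[
II=\int n\,\Phi^{ij}\,\tr(\Phi^{-1}\Psi_jA\Phi A\Psi_i).
\]
For $r=1,\dots,d$ we introduce the real matrices
\[
B_r=(\Phi^{-\frac12})_{ri}\,\Psi_i,\qquad X_r=\Phi^{-\frac12}B_rA\,\Phi^{\frac12}.
\]
The matrices $A$ and $B_r$ are symmetric, and $\Phi^{ij}=\sum_r(\Phi^{-\frac12})_{ri}(\Phi^{-\frac12})_{rj}$. It follows that
\begin{align*}
\Phi^{ij}\tr(\Psi_iA\Psi_jA)&=\sum_r\tr(B_rAB_rA)=\sum_r\tr(X_r^2),\\
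\Phi^{ij}\tr(\Phi^{-1}\Psi_jA\Phi A\Psi_i)&=\sum_r\tr(\Phi^{-1}B_rA\Phi AB_r)=\sum_r\tr(X_rX_r^{T}).
\end{align*}
Adding the two lines, we find
\[
I+II=\frac12\sum_r\int n\,\tr\big((X_r+X_r^T)^2\big),
\]
which is nonnegative because $X_r+X_r^T$ is real and symmetric.
\end{proof}

\begin{remark}
For $d=1$ and $A=1$ we have $\Phi=LM^{-1}n$, and the left-hand side of \eqref{quantum} is $2LM^{-1}\int(\partial_xn)^2$. This is the positive term that appears in the one-dimensional identity of \cite{PV}. Notice also that the signature of $A$ plays no role in the proof.
\end{remark}

\section{The multilinear virial estimate and proof of Theorem \ref{main}}

We now differentiate the virial functional associated with the weight of Proposition \ref{weight}.

\begin{prop}\label{virial}
Let $u_0,\dots,u_d$ be solutions of \eqref{schr} on $\R\times\T$ which are trigonometric polynomials in $x$, and let
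\[
M=\sum_{j=0}^d\int|u_j|^2,\qquad K=\sum_{j=0}^d\int|A\nabla u_j|^2 .
\]
Then $M$ and $K$ do not depend on $t$, and for every $T>0$,
\begin{equation}\label{periodic}
\int_{-T}^T\int|W(u_0,\dots,u_d)|^{\frac2d}\,dx\,dt\leq M^{\frac1d}\Big(\sqrt{\frac{MK}{d}}+\frac{2TK}{dL}\Big).
\end{equation}
\end{prop}

\begin{proof}
The conservation of $M$ and $K$ follows from Parseval's identity. Let $\varepsilon>0$. Constants solve \eqref{schr}, so Proposition \ref{laws} applies to the nonvanishing function $u=(u_0,\dots,u_d,\varepsilon)$. Its mass is $M_\varepsilon=\int n=M+\varepsilon^2L^d$, and
\[
\int\tr S=4K,\qquad \int|J|\leq2\sqrt{M_\varepsilon K}.
\]
Let $\psi$ and $\Phi$ be associated with $n$ by Proposition \ref{weight}, and define
\[
V(t)=\int\nabla\psi\cdot J .
\]
By \eqref{piola} we have
\begin{equation}\label{Vbound}
|V(t)|\leq2\sqrt d\,L\sqrt{M_\varepsilon K}.
\end{equation}
By \eqref{cons} and an integration by parts,
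\[
V'(t)=\int\nabla\partial_t\psi\cdot J+\int\tr(\nabla^2\psi\,S)=\int\nabla\partial_t\psi\cdot J+\int\tr(\Phi S)-4K .
\]
We insert the decomposition \eqref{split} and obtain
\[
V'(t)+4K=\int\tr(\Phi P)+\Big(\int\frac{\Phi J\cdot J}{n}+\int\nabla\partial_t\psi\cdot J\Big)-\sum_{k,l}\int n\,\Phi_{kl}D_kD_l\log n .
\]
By Proposition \ref{signs}, the right-hand side is at least $\int\tr(\Phi P)$. Next we apply the arithmetic-geometric mean inequality to the eigenvalues of $\Phi^{1/2}P\Phi^{1/2}$, and then \eqref{MA} and \eqref{gram}:
\[
\tr(\Phi P)\geq d\,(\det\Phi\,\det P)^{\frac1d}=dLM_\varepsilon^{-\frac1d}(n\det P)^{\frac1d}\geq4dLM_\varepsilon^{-\frac1d}\,|W(u_0,\dots,u_d)|^{\frac2d}.
\]
Integrating in time and using \eqref{Vbound}, we get
\[
4dLM_\varepsilon^{-\frac1d}\int_{-T}^T\int|W(u_0,\dots,u_d)|^{\frac2d}\,dx\,dt\leq4\sqrt d\,L\sqrt{M_\varepsilon K}+8TK .
\]
We let $\varepsilon\to0$ to obtain \eqref{periodic}.
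\end{proof}

\begin{proof}[Proof of Theorem \ref{wronsk}]
Assume first that $u_j=Ef_j$ with $f_j\in\mathcal C^\infty_0(\R^d)$. Consider the Riemann sums
\[
u_j^L(t,x)=\Big(\frac{2\pi}L\Big)^d\sum_{\xi\in\frac{2\pi}L\Z^d}e^{i(x\cdot\xi-tA\xi\cdot\xi)}f_j(\xi).
\]
They are $L$-periodic solutions of \eqref{schr} and trigonometric polynomials in $x$. As $L\to\infty$, we have $u_j^L\to u_j$ and $\nabla u_j^L\to\nabla u_j$ uniformly on compact subsets of $\R^{1+d}$. By Parseval's identity,
\[
\int_\T|u_j^L|^2\,dx=(2\pi)^d\Big(\frac{2\pi}L\Big)^d\sum_{\xi\in\frac{2\pi}L\Z^d}|f_j(\xi)|^2\longrightarrow(2\pi)^d\|f_j\|_{L^2}^2=\|u_j(0)\|_{L^2}^2,
\]
and in the same way $\int_\T|A\nabla u_j^L|^2\,dx\to\|A\nabla u_j(0)\|_{L^2}^2$.

Fix $T$ and $R$. For $L>2R$ the ball $\{|x|\leq R\}$ embeds in $\T$. We apply \eqref{periodic} to the $u_j^L$, restrict the integral on the left to this ball, and let $L\to\infty$. The term $2TK/(dL)$ tends to zero, and we obtain the bound of Theorem \ref{wronsk} for the integral over $\{|t|\leq T,\ |x|\leq R\}$. The bound does not depend on $T$ and $R$, so it holds on $\R^{1+d}$.

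For general data in $H^1$, we approximate them in $H^1$ by data of the previous kind. The solutions converge in $L^\infty(\R;H^1)$. Along a subsequence they converge almost everywhere on $\R^{1+d}$, together with their gradients, and Fatou's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_j=Ef_j$. Since $\|u_j(0)\|_{L^2}=(2\pi)^{d/2}\|f_j\|_{L^2}$, we may use the norms $\|u_j(0)\|_{L^2}$ on the right-hand side of \eqref{endpoint}. The proof has two steps.

\medskip
\noindent{\em First step: reduction to the case}
\begin{equation}\label{normal}
A\xi\in[-1,1]^d\ \text{ for all }\xi\in U,\qquad|\Theta|\geq\kappa^{-1}\ \text{ on }U_0\times\dots\times U_d .
\end{equation}
Let $(\xi_0^*,\dots,\xi_d^*)$ maximize $|\Theta|$ on $U^{d+1}$. The maximum $\Theta^*$ lies in $[\theta,\kappa\theta]$. Translating all frequencies by $-\xi_0^*$ does not change $\Theta$, and it replaces $|u_j(t,x)|$ by $|u_j(t,x+2tA\xi_0^*)|$. It thus preserves both sides of \eqref{endpoint}, and we may assume that $\xi_0^*=0$.

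Let $B$ be the matrix with columns $A\xi_1^*,\dots,A\xi_d^*$, so that $|\det B|=\Theta^*$. The functions $\tilde u_j(t,y)=u_j(t,By)$ solve \eqref{schr} with the matrix $\tilde A=B^{-1}AB^{-T}$. Their frequencies are $\eta=B^T\xi$ with $\xi\in U_j$, and $\tilde A\eta=B^{-1}A\xi$. By Cramer's rule, the $k$-th coordinate of $B^{-1}A\xi$ is
\[
\frac{\Theta(\xi_0^*,\dots,\xi_{k-1}^*,\xi,\xi_{k+1}^*,\dots,\xi_d^*)}{\Theta(\xi_0^*,\dots,\xi_d^*)},
\]
which lies in $[-1,1]$ for $\xi\in U$. The new transversality function is $\Theta/\det B$. Hence the $\tilde u_j$ satisfy \eqref{normal}. Moreover
\[
\Big\|\prod_ju_j\Big\|_{L^{2/d}}=(\Theta^*)^{\frac d2}\Big\|\prod_j\tilde u_j\Big\|_{L^{2/d}},\qquad
\prod_j\|\tilde u_j(0)\|_{L^2}=(\Theta^*)^{-\frac{d+1}2}\prod_j\|u_j(0)\|_{L^2}.
\]
As $(\Theta^*)^{-1/2}\leq\theta^{-1/2}$, it remains to prove that $\|\prod_ju_j\|_{L^{2/d}}\leq C(d,\kappa)$ when \eqref{normal} holds and $\|u_j(0)\|_{L^2}=1$ for every $j$.

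\medskip
\noindent{\em Second step: inversion of the Wronskian.}
For $w=(w_0,\dots,w_d)\in(\R^d)^{d+1}$, let $p(w)$ be the determinant of the matrix with columns $(1,w_j)$, so that $\Theta=p(A\xi_0,\dots,A\xi_d)$. Fix $\chi\in\mathcal C^\infty(\R)$ with $\chi(s)=0$ for $|s|\leq\frac12$ and $\chi(s)=1$ for $|s|\geq1$. Fix also $\zeta\in\mathcal C_0^\infty((-\pi,\pi)^{d(d+1)})$ equal to $1$ on $[-1,1]^{d(d+1)}$. The function
\[
m(w)=\zeta(w)\,\frac{\chi(\kappa p(w))}{p(w)}
\]
is smooth and depends only on $d$ and $\kappa$. Its Fourier series
\[
m(w)=\sum_{\nu=(\nu_0,\dots,\nu_d)\in(\Z^d)^{d+1}}c_\nu\,e^{i\sum_j\nu_j\cdot w_j},\qquad w\in[-\pi,\pi]^{d(d+1)},
\]
has rapidly decreasing coefficients. By \eqref{normal}, on $U_0\times\dots\times U_d$ we have
\begin{equation}\label{one}
1=\Theta(\xi_0,\dots,\xi_d)\sum_\nu c_\nu\prod_{j=0}^de^{iA\nu_j\cdot\xi_j}.
\end{equation}
On the other hand, the multilinearity of the determinant gives
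\[
W(Ef_0,\dots,Ef_d)(t,x)=i^d\int_{(\R^d)^{d+1}}\Theta(\xi_0,\dots,\xi_d)\prod_{j=0}^de^{i(x\cdot\xi_j-tA\xi_j\cdot\xi_j)}f_j(\xi_j)\,d\xi_0\cdots d\xi_d .
\]
We insert \eqref{one} in the integral that defines $\prod_jEf_j$. The series converges uniformly and the $f_j$ are integrable, so at every point $(t,x)$,
\begin{equation}\label{expansion}
\prod_{j=0}^du_j=i^{-d}\sum_\nu c_\nu\,W(u_0^\nu,\dots,u_d^\nu),\qquad u_j^\nu(t,x)=u_j(t,x+A\nu_j).
\end{equation}
Each $u_j^\nu$ solves \eqref{schr}. It satisfies $\|u_j^\nu(0)\|_{L^2}=1$ and, by \eqref{normal}, $\|A\nabla u_j^\nu(0)\|_{L^2}\leq\sqrt d$. Theorem \ref{wronsk} gives
\[
\int_{\R^{1+d}}|W(u_0^\nu,\dots,u_d^\nu)|^{\frac2d}\,dx\,dt\leq(d+1)^{1+\frac1d}\qquad\text{for every }\nu.
\]
If $d\geq2$, the function $s\mapsto s^{2/d}$ is subadditive on $[0,\infty)$, and \eqref{expansion} yields
\[
\int_{\R^{1+d}}\Big|\prod_{j=0}^du_j\Big|^{\frac2d}\,dx\,dt\leq(d+1)^{1+\frac1d}\sum_\nu|c_\nu|^{\frac2d}\leq C(d,\kappa).
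\]
If $d=1$, we use the triangle inequality in $L^2$ instead. This proves Theorem \ref{main}.
\end{proof}

\section*{Appendix}

For $k+1$ transversal factors with $k<d$, the estimate in $L^{2/k}$ was proved in \cite{BCT}, again with a loss $R^\varepsilon$. We show here that Theorem \ref{main} removes this loss for paraboloids. Depending on the signature of $A$, curvature may allow smaller exponents; we do not address that question.

\begin{thmA}
Let $1\leq k<d$. Let $U_0,\dots,U_k\subset\R^d$ be compact sets such that $\xi_0,\dots,\xi_k$ are affinely independent whenever $\xi_j\in U_j$. There exists $C$ such that for all $f_j\in L^2$ supported in $U_j$,
\[
\Big\|\prod_{j=0}^kEf_j\Big\|_{L^{2/k}(\R^{1+d})}\leq C\prod_{j=0}^k\|f_j\|_{L^2}.
\]
\end{thmA}

We first extend \eqref{endpoint} to vector-valued functions, and then we apply it in $k$ of the space variables.

\subsection*{The vector-valued estimate}
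Let $\mathcal H$ be a separable Hilbert space. We claim that, for $f_j\in L^2(U_j;\mathcal H)$ and under the assumptions of Theorem \ref{main},
\begin{equation}\tag{A.1}\label{vector}
\Big\|\prod_{j=0}^d\|Ef_j\|_{\mathcal H}\Big\|_{L^{2/d}(\R^{1+d})}\leq C\prod_{j=0}^d\|f_j\|_{L^2(U_j;\mathcal H)} .
\end{equation}
By monotone convergence we may take $\mathcal H=\C^N$. Let $r=2/d$ and $g_j=\sum_\alpha\gamma_{j\alpha}f_{j,\alpha}$, where the $\gamma_{j\alpha}$ are independent standard complex Gaussian variables. There is $c_r>0$ such that $\mathbb E|Eg_j(t,x)|^r=c_r\|Ef_j(t,x)\|_{\mathcal H}^r$. Since $r\leq2$, we also have $\mathbb E\|g_j\|_{L^2}^r\leq\|f_j\|_{L^2(U_j;\mathcal H)}^r$. We apply \eqref{endpoint} to the $g_j$, raise it to the power $r$ and take expectations. As the $g_j$ are independent, this gives \eqref{vector}.

\subsection*{Proof of Theorem A}
By compactness and a finite decomposition of the $f_j$, it suffices to consider sets $U_j$ contained in small balls around affinely independent points $\xi_0^*,\dots,\xi_k^*$.

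Choose a $k\times d$ matrix $\Pi$ such that $\Pi A\Pi^T$ is invertible and the points $\Pi A\xi_j^*$ are affinely independent. This is possible because, $A$ being invertible, each of the two conditions fails only on the zero set of a nonzero polynomial in the entries of $\Pi$. After a linear change of variables, as in the first step of the proof of Theorem \ref{main}, we may assume that $\Pi x=x'$, where $x=(x',x'')\in\R^k\times\R^{d-k}$.

Let $(A_1\ A_2)$ be the first $k$ rows of $A$, where $A_1=\Pi A\Pi^T$, and put $\eta=\xi'+A_1^{-1}A_2\xi''$. Then
\[
A\xi\cdot\xi=A_1\eta\cdot\eta+q(\xi''),\qquad A_1\eta=\Pi A\xi,
\]
for some real quadratic form $q$. If the balls are small enough, the images $U_j'$ of the $U_j$ under $\xi\mapsto\eta$ are therefore transversal for the extension operator $E_1$ associated with $A_1$ on $\R^{1+k}$.

Let $\mathcal H=L^2(\R^{d-k})$, and define $g_j\in L^2(U_j';\mathcal H)$ by $g_j(\eta)(\xi'')=f_j(\eta-A_1^{-1}A_2\xi'',\xi'')$. Then $g_j$ and $f_j$ have the same norm, and by Plancherel's theorem in $x''$,
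\[
\|Ef_j(t,x',\cdot)\|_{L^2(\R^{d-k})}=(2\pi)^{\frac{d-k}2}\|E_1g_j(t,x')\|_{\mathcal H}.
\]
The functions $Ef_j(t,x',\cdot)$ have their Fourier transforms supported in a fixed compact set. H\"older's and Bernstein's inequalities thus give
\[
\Big\|\prod_{j=0}^kEf_j(t,x',\cdot)\Big\|_{L^{2/k}(\R^{d-k})}\leq\prod_{j=0}^k\|Ef_j(t,x',\cdot)\|_{L^{\frac{2(k+1)}k}(\R^{d-k})}\leq C\prod_{j=0}^k\|E_1g_j(t,x')\|_{\mathcal H}.
\]
We take the $L^{2/k}$ norm in $(t,x')$ and apply \eqref{vector} with $k$ in place of $d$. \qed

\end{document}
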